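\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\op}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
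\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Semi-classical weights and equivariant traces for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dryden, Guillemin and Sena-Dias expanded the equivariant spectral measure of a torus-invariant semi-classical operator at a regular value of the moment map. We obtain a complete expansion for every proper cocompact action of a connected linear reductive group, compact or not. It needs no condition on the moment map, is uniform over the whole unitary dual, and contains only integer powers of $h$. We identify the leading term and prove a Weyl law with sharp remainder, which for the Laplacian holds in every irreducible unitary representation. Examples show that the results do not extend to solvable, or even nilpotent, groups.
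\end{abstract}

\maketitle

\section{Introduction}

How are the eigenvalues of an invariant operator shared among the representations of its symmetry group? For a torus $\bbT^m$ acting on a compact manifold, Dryden, Guillemin and Sena-Dias \cite[Thm.~5.1]{dgs} give a complete asymptotic expansion of the spectral measure in the weight $\alpha/h$, provided $\alpha$ is a regular value of the moment map. The goal of this paper is to replace the torus by a reductive group, which need not be compact, and the characters by arbitrary irreducible unitary representations. The regularity assumption will be dropped as well.

Let $G$ be a connected linear reductive group, that is, a closed connected group of matrices stable under conjugate transpose. Suppose $G$ acts properly and isometrically on a connected Riemannian manifold $X^n$, with $X/G$ compact. Let $\Phi:T^*X\to\fg^*$ be the moment map, $H$ a principal isotropy group, $X_0$ the union of the principal orbits, and $\kappa=\dim X_0/G$. Let $\op_h$ be an invariant, formally self-adjoint semi-classical differential operator of positive order, with coefficients smooth in $h\geq0$. We assume its leading symbol $p_0$ is elliptic; the main example is $h^2\Delta+V$. For a unitary representation $(\pi,\cH_\pi)$, let $\op_h^\pi$ be the operator induced on
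$$
C^\infty(X)^\pi=\{f\in C^\infty(X,\cH_\pi): f(gx)=\pi(g)f(x)\}.
$$
If $\pi$ is irreducible and $h$ is small, $\op_h^\pi$ has discrete spectrum. We study the spectral measure
$$
\mu_{\pi,h}(\rho)=\tr\rho(\op_h^\pi),\qquad \rho\in C_0^\infty(\bbR).
$$

The role of the weights is played by the parameters of the \emph{basic representations} $\pi_{\lambda,\nu}$, recalled in \S\ref{sec:weights}. These come in finitely many series, with $\lambda$ discrete and $\nu$ continuous. Those with real $\nu$ are unitary and include all irreducible tempered representations. A \emph{linear set} is a set $\lambda_0+\bbN v_1+\dots+\bbN v_s$ with linearly independent $v_i$. Here is a rough form of our main result; the precise form is Theorem \ref{mainthm}.

\begin{thm}\label{thm:uniform}
In each series, the range of $\lambda$ can be split into finitely many linear sets, depending only on the action, on each of which
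$$
\mu_{\pi_{\lambda,\nu},h}(\rho)\sim h^{-D}\sum_{j=0}^\infty h^jc_j(h\lambda,h\nu)\qquad(\nu\text{ real}),
$$
with $D$ an integer and the $c_j$ smooth. The expansion is uniform while $(h\lambda,h\nu)$ stays bounded, and the left side vanishes when $(h\lambda,h\nu)$ is large. For an arbitrary irreducible unitary $\pi$, the expansion of $\mu_{\pi,h}(\rho)$ is an integer combination of expansions of this kind, with remainders uniform in $\pi$.
\end{thm}

The analogue of the sequence of weights $\alpha/h$ is a \emph{ladder of level $\alpha$} (Definition \ref{def:ladder}). Examples are the tempered sequences $\pi_N=\pi_{(\lambda,\nu)+N\alpha}$ and, at level $0$, any constant sequence of irreducible unitary representations. Let $\mathcal N_\alpha\subset\fg^*$ be the set where every invariant polynomial takes the same value as at $\alpha$. We call $E$ \emph{non-critical} if the Hamiltonian vector field of $p_0$ is nowhere tangent to a $G$-orbit on $p_0^{-1}(E)\cap\Phi^{-1}(\mathcal N_\alpha)$.

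\begin{thm}\label{thm:ladder}
Let $(\pi_N)$ be a ladder of any level and let $h=1/N$. There is an integer $q$ such that, on each residue class of $N$ modulo $q$, either $\mu_{\pi_N,h}(\rho)$ eventually vanishes for each $\rho$, or
\begin{equation}\label{eq:ladder}
\mu_{\pi_N,h}(\rho)\sim(2\pi h)^{-d}\sum_{j=0}^\infty h^j\mu_j(\rho),\qquad \mu_0=(p_0)_*\vol .
\end{equation}
Here $d\geq\kappa$ is an integer, the $\mu_j$ are distributions, and $\vol$ is a nonzero measure on $T^*X_0/G$ which does not depend on $\op_h$. If $a<b$ are non-critical, the number of eigenvalues in $[a,b]$ is
\begin{equation}\label{eq:sharp}
(2\pi h)^{-d}\vol\{a\leq p_0\leq b\}+O(h^{1-d}).
\end{equation}
\end{thm}

We describe $d$ and $\vol$ in \S\ref{sec:leading}. For an effective action of $\bbT^m$ and $\pi_N=\chi_{N\alpha}$, we get $d=n-m$, and $\vol$ is the reduced symplectic volume, whether or not $\alpha$ is a regular value. At a regular value \eqref{eq:ladder} is therefore the expansion of \cite{dgs}, whose oscillating terms account for the dependence on the residue class. We do not obtain geometric formulas for the lower coefficients at singular values.

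For a fixed representation there is no condition on the energy.

\begin{thm}\label{thm:fixed}
Let $\pi$ be any irreducible unitary representation of $G$ with $\cH_\pi^H\neq0$. There are an integer $d\geq\kappa$ and a constant $c>0$ such that
$$
\#\{\text{eigenvalues of }\Delta^\pi\text{ in }[0,E]\}=cE^{d/2}+O(E^{(d-1)/2}),
$$
and $\tr e^{-t\Delta^\pi}\sim\sum_{j\geq0}a_jt^{(j-d)/2}$ as $t\to0$. If $H$ is trivial, $d-\kappa$ is the Gelfand--Kirillov dimension of $\pi$.
\end{thm}

The remainder cannot be improved in general, as the round sphere with the trivial group shows. One would like to have these theorems for every Lie group for which the spectra are discrete. This is false, because logarithms can appear in the leading term (Proposition \ref{prop:solv}).

Most earlier work concerns compact groups. The result of \cite{dgs} has a version for compact connected groups at regular levels (\cite[\S12.13]{gs}; see also \cite{gw}), and Ceki\'c and Lefeuvre \cite{cl} treat free actions uniformly in the weight. For a fixed representation, the leading term is due to Donnelly \cite{d} and to Br\"uning and Heintze \cite{bh1}. The heat expansion of \cite{bh2} allows logarithms, which were excluded in special cases in \cite{bs}, and logarithms also enter the remainders of Ramacher \cite{ra} and of K\"uster and Ramacher \cite{kr1}. For circle actions, \cite{kr2} gives a complete expansion of the underlying oscillatory integrals at singular values. For non-compact groups, the closest results we know concern the case $X=G$. They are the operator calculi of Manchon \cite{ma} and of Nelson and Venkatesh \cite{nv}, where traces are computed by the Kirillov formula, and the expansion of characters at the identity by Barbasch and Vogan \cite{bv}.

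Three difficulties have to be handled together: the action has singular orbits, the coadjoint orbits are non-compact and degenerate to the nilpotent cone, and most of the non-tempered representations have no Kirillov formula of the usual kind. We avoid stationary phase. Instead we show that certain finite-dimensional traces are \emph{exactly polynomial} in all the parameters, on pieces which do not depend on the operator. Unitarity bounds these traces, and Markov's inequality turns the bound into a complete expansion.

Several ingredients are borrowed. The passage to a linear action imitates the embedding proof of the index theorem \cite{as}. The polynomiality argument extends the homological proof of Blattner's formula \cite{kv}. The passage from piecewise quasi-polynomials to asymptotics is in the spirit of \cite{lpv}. The use of Markov's inequality on a grid goes back to Ehlich and Zeller \cite{ez}. The sharp remainder follows the Tauberian scheme of H\"ormander \cite{ho} and Ivrii \cite{iv}.

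Section \ref{sec:weights} collects the representation theory. In \S\ref{sec:reduction} we define the reduced operators and pass to a linear model, and in \S\ref{sec:counting} we prove polynomiality. Section \ref{sec:expansion} contains the main theorem, \S\ref{sec:weyl} the proofs of Theorems \ref{thm:ladder} and \ref{thm:fixed}, and \S\ref{sec:solv} the counterexamples.

\section{Semi-classical weights for reductive groups}\label{sec:weights}

Let $K$ be the group of unitary matrices in $G$, let $\fg=\fk\oplus\fp$ be the Cartan decomposition, and give $\fg$ the inner product $\re\tr(Z_1Z_2^*)$. We write weights as real linear forms, so that $\gamma$ stands for the character $e^{i\gamma}$.

Let $MAN_+$ be a standard parabolic subgroup such that the identity component $M_0$ of $M$ has a compact Cartan subgroup $T\subset K_0:=K\cap M_0$. Fix a finite subgroup $\Gamma$ of the compact center $Z_M$ with $M_0\Gamma=M_0Z_M$. A \emph{series} consists of such a parabolic subgroup, a character $\vartheta$ of $\Gamma$, and a system of positive roots for $(\fm,\ft)$, with half sum $\delta$. There are finitely many series. Let $\Lambda$ be the set of dominant $\lambda\in\ft^*$ such that $\lambda+\delta$ is a character of $T$ agreeing with $\vartheta$ on $\Gamma\cap T$. For $\lambda\in\Lambda$ let $\sigma_\lambda$ be the corresponding discrete series representation of $M_0$, or limit of discrete series. It is unitary, and irreducible or zero. The basic representations are
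$$
\pi_{\lambda,\nu}=\operatorname{Ind}_{M_0\Gamma AN_+}^G(\sigma_\lambda\otimes\vartheta\otimes e^{i\nu}\otimes1),\qquad\lambda\in\Lambda,\ \nu\in\fa_\bbC^*,
$$
with normalized induction, realized on functions on $K$. The infinitesimal character of $\pi_{\lambda,\nu}$ is $i(\lambda+\nu)$. Every irreducible tempered representation is basic with real $\nu$ (\cite{kz}, \cite[Chap.~XIV]{kn}). If $G$ is a torus, $\pi_\lambda$ is just the character $\lambda$.

We use Zuckerman's description of $\sigma_\lambda$ \cite[Chap.~V and \S XI.8]{kv}. Let $\mathfrak b\subset\fm_\bbC$ be the Borel subalgebra of the positive roots, and let $\cV_\lambda$ be the $T$-finite part of $\operatorname{Hom}_{\mathfrak b}(U(\fm),\bbC_{\lambda+\delta})$. Let $\mathsf Z$ be the functor taking an $(\fm,T)$-module to its largest $(\fm,K_0)$-submodule, and let $s_0=\frac12\dim K_0/T$. Then
\begin{equation}\label{eq:zuck}
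R^j\mathsf Z(\cV_\lambda)=0\quad(j\neq s_0),\qquad R^{s_0}\mathsf Z(\cV_\lambda)=(\sigma_\lambda)_{K_0\text{-finite}}.
\end{equation}
The module $\cV_\lambda$ is the space of polynomial functions on the unipotent group opposite to $\mathfrak b$. Take exponential coordinates $z_\beta$ on this group, indexed by the positive roots. The monomial $z^b$ has weight $\lambda+\delta+\sum b_\beta\beta$. Since the adjoint action of a unipotent group is polynomial, $\fm$ acts by differential operators whose coefficients are polynomials in $z$ and $\lambda$.

We denote the distribution character of $\pi$ by $\Theta_\pi$.

\begin{lemma}\label{lem:char}
There is a constant $C_0$ such that, for every irreducible unitary $\pi$, we have $\Theta_\pi=\sum m_i\Theta_{\pi_i}$, where the $\pi_i=\pi_{\lambda_i,\nu_i}$ are basic and have the infinitesimal character of $\pi$, the $m_i$ are integers, $\sum|m_i|\leq C_0$ and $|\im\nu_i|\leq C_0$.
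\end{lemma}
\begin{proof}
By the Langlands classification and \cite{kz}, an irreducible admissible representation occurs once in its standard module, which has a basic character with Langlands exponent of length $|\im\nu|$. The other composition factors have strictly shorter exponents, and the exponents of unitary representations are bounded \cite[IV.4.13, IV.5.2]{bw}. We solve for $\Theta_\pi$ recursively. The depth of the recursion is bounded, because $|\im\nu|$ takes boundedly many values for a given infinitesimal character. The number of terms at each step is bounded, by the subrepresentation theorem for $M$ and the uniform bound on the length of principal series \cite[\S4]{ko}.
\end{proof}

We may enlarge $C_0$ at will. Let $\cR$ consist of the irreducible unitary representations and the basic representations with $|\im\nu|\leq C_0$. Write $|\pi|$ for the norm of the infinitesimal character, and $\cH_\pi(r)$ for the sum of the $K$-types whose highest weight has length at most $r$.

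\begin{lemma}\label{lem:bounds}
For $\pi\in\cR$, the restriction $\pi|_K$ is unitary and contains each $K$-type $\tau$ at most $\dim\tau$ times. Uniformly in $\pi\in\cR$, the norm $\|\pi(g)\|$ is locally bounded, and for $Z\in\fg$ and $v\in\cH_\pi(r)$,
\begin{equation}\label{eq:growth}
\pi(Z)v\in\cH_\pi(r+C),\qquad\|\pi(Z)v\|\leq C|Z|(1+r+|\pi|)\|v\|.
\end{equation}
\end{lemma}
\begin{proof}
The multiplicity bound is Harish-Chandra's for irreducible unitary representations \cite[Thm.~8.1]{kn}. It passes from $\sigma_\lambda$ to $\pi_{\lambda,\nu}$ by Frobenius reciprocity. Tensoring with $\fg$ moves highest weights by a bounded amount, which gives the first part of \eqref{eq:growth}. For an orthonormal basis $Z_i$ of $\fg$, the element $\sum Z_i^2$ is a linear combination of the Casimir elements of $G$ and $K$. This gives the second part when $\pi$ is unitary. Finally, $\pi_{\lambda,\nu}(g)$ is $\pi_{\lambda,\re\nu}(g)$ followed by multiplication by a function on $K$ which depends only on $(g,\im\nu)$, and does so smoothly.
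\end{proof}

\section{Quantum reduction}\label{sec:reduction}

\subsection{Invariant operators}
We use $G$-invariant semi-classical pseudodifferential operators whose kernels are supported within a bounded distance of the diagonal and whose symbols are smooth in $h\geq0$. Invariant symbols can be quantized invariantly by means of the exponential map. Since $X/G$ is compact, the usual symbol calculus \cite{ds,gs} applies. An operator is \emph{negligible} if its kernel is $O(h^\infty)$ in $C^\infty$. Let $\Psi_c(X)$ be the set of operators whose symbols, up to a negligible operator, are supported in a set which is compact modulo $G$.

Fix a real $\varphi\in C_0^\infty(X)$ with $\int_G\varphi(gx)^2dg=1$. For $\pi\in\cR$, complete $C^\infty(X)^\pi$ to a Hilbert space $L^2(X)^\pi$ in the norm $\|\varphi f\|_{L^2}$. This norm is equivalent, uniformly in $\pi$, to the $L^2$ norm on any large compact set. An invariant operator $B$ induces an operator $B^\pi$, which is therefore uniformly bounded if $B$ has order zero. If $\pi$ is unitary then $(B^*)^\pi$ is the formal adjoint of $B^\pi$. Indeed, as $G$ is unimodular, an invariant function on $X\times X$ has the same integral against $\varphi(x)^2$ as against $\varphi(y)^2$.

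\begin{lemma}\label{lem:trace}
There is a $k$ such that, for invariant $C^k$ kernels $B$ supported within a fixed distance of the diagonal, the trace norm of $B^\pi$ is at most $C\|B\|_{C^k}$, uniformly in $\pi\in\cR$. Moreover
\begin{equation}\label{eq:trace}
\tr B^\pi=\Theta_\pi(k_B),\qquad k_B(g)=\int_X\varphi(x)^2B(x,gx)\,dx.
\end{equation}
\end{lemma}
\begin{proof}
The map $\iota f=\varphi f$ into $L^2(X,\cH_\pi)$ has the uniformly bounded left inverse $\iota'u(x)=\int_G\pi(g)(\varphi u)(g^{-1}x)\,dg$. The operator $\iota B^\pi\iota'$ has the compactly supported kernel
$$
\varphi(x)\varphi(y)\int_GB(x,gy)\pi(g)\,dg .
$$
It stays bounded after composition with a power of the Laplacian in $x$ and a power of the Casimir operator of $K$, since the latter can be moved onto $B$ by integration by parts. By the multiplicity bound of Lemma \ref{lem:bounds}, this gives the trace norm estimate. Integration over the diagonal gives \eqref{eq:trace}.
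\end{proof}

The same argument applies to operators on equivariant vector bundles.

\begin{lemma}\label{lem:calculus}
Let $\pi\in\cR$ be unitary and let $h$ be small. Then $\op_h^\pi$ is essentially self-adjoint with discrete spectrum. The following hold uniformly in $\pi$.
\begin{enumerate}
\item For $\rho\in C_0^\infty(\bbR)$ there is a $B\in\Psi_c(X)$, independent of $\pi$, with leading symbol $\rho(p_0)$ and microsupport in $p_0^{-1}(\operatorname{supp}\rho)$, such that $\rho(\op_h^\pi)-B^\pi=O(h^\infty)$ in trace norm.
\item If $f$ lies in the spectral subspace of a fixed compact interval, then $(h\partial)^\gamma f$ has $L^2$ norm $O(\|f\|)$ on compact sets, for all $\gamma$. If this subspace is nonzero, then $h|\pi|\leq C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Local elliptic estimates hold for functions with values in a Hilbert space, with the scalar constants. They give essential self-adjointness and the bounds on $(h\partial)^\gamma f$. A central element of $U(\fg)$ of degree $k$ acts on $f$ both as a differential operator of order $k$ and through the infinitesimal character. Its value is thus $O(h^{-k})$, whence $h|\pi|\leq C$.

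For each $J$, the parametrix construction \cite[Chap.~8]{ds} gives invariant operators with $(\op_h-z)Q_J(z)=1+h^JR_J(z)$. Here $R_J(z)$ has order $-J$ and seminorms bounded by powers of $|\im z|^{-1}$. By Lemma \ref{lem:trace}, for large $J$ the trace norm of $R_J(z)^\pi$ is at most $Ch^{-n-k}$ times a power of $|\im z|^{-1}$. Insert this in the Helffer--Sj\"ostrand formula for $\rho(\op_h^\pi)$. The $Q_J(z)$ contribute the usual symbols $\sum_\ell b_{j,\ell}\,\rho^{(\ell)}(p_0)$, and their Borel sum defines $B$. This proves (1), and hence the discreteness of the spectrum.
\end{proof}

\subsection{A linear model}
By Abels' theorem \cite{ab}, $X=G\times_KY$ for a compact connected $K$-manifold $Y$. Every orbit in $X$ thus has a tubular neighborhood inside $G\times_{H'}V$, where $H'=K_y$ for some $y\in Y$ and $V$ is the slice representation at $y$.

Let $F$ be a finite-dimensional $H'$-module. Equivariant $\cH_\pi$-valued sections of the associated bundle on $G\times_{H'}V$ are determined by their restrictions to $V$, which lie in $(L^2(V)\otimes F\otimes\cH_\pi)^{H'}$. Let $\fs\subset\fg$ be the orthogonal complement of the Lie algebra of $H'$. Then $(Z,v)\mapsto e^Zv$ is a chart for small $Z\in\fs$, and $f(e^Zv)=\pi(e^Z)f(v)$. Writing in this chart an operator $B\in\Psi_c$ supported in the tube, we obtain
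\begin{equation}\label{eq:model}
B^\pi=\int_\fs\chi(hZ)\,\Op_h(b_Z)\otimes\pi(e^{hZ})\,dZ+O(h^\infty).
\end{equation}
Here $\Op_h$ is the Weyl quantization on $V$, and $\chi$ is a radial cutoff equal to $1$ near $0$ and supported in $|Z|\leq1$. The symbol
$$
b(v,\eta,\zeta;h)=\int_\fs b_Z(v,\eta;h)e^{i\zeta(Z)}dZ
$$
is an $H'$-equivariant element of $C_0^\infty(T^*V\times\fs^*\times[0,1],\End F)$. Conversely, any such $b$ defines a kernel $B(v,e^Zv')$, which extends by invariance to an element of $\Psi_c$. Changes of cutoff alter the kernel by a rapidly decreasing $O(h^\infty)$ term, so the error in \eqref{eq:model} is uniform in trace norm, as in Lemma \ref{lem:trace}.

By the Mostow--Palais theorem, $Y$ embeds equivariantly in an orthogonal $K$-module $W$. From now on $F=\bigwedge W_\bbC$.

\begin{prop}\label{prop:linear}
For each $B\in\Psi_c(X)$ there is a $K$-equivariant symbol $b\in C_0^\infty(T^*W\times\fp^*\times[0,1],\End F)$ such that the operator
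$$
\mathbf B^\pi=\int_\fp\chi(hZ)\,\Op_h(b_Z)\otimes\pi(e^{hZ})\,dZ\quad\text{on }(L^2(W)\otimes F\otimes\cH_\pi)^K
$$
satisfies $\tr B^\pi=\tr\mathbf B^\pi+O(h^\infty)$, uniformly in $\pi\in\cR$.
\end{prop}
\begin{proof}
By an invariant partition of unity, we may suppose that $B$ is supported in a small tube around the orbit of $y\in Y$. The slice of $W$ at $y$ is $V\oplus V'$, where $V'\subset W$ is the normal space to $Y$. Let $h\mathsf N$ be the harmonic oscillator on $V'$, normalized to have eigenvalues $hl$, $l\in\bbN$. Its eigenspaces are isomorphic to $S^lV'_\bbC$. Choose $\phi\in C_0^\infty(\bbR)$ with small support and $\phi(0)=1$, and put
$$
B'=\sum_j(-1)^j\phi(h\mathsf N+hj)\otimes\operatorname{pr}_j\quad\text{on }L^2(V')\otimes F,
$$
where $\operatorname{pr}_j$ is the orthogonal projection onto $\bigwedge^jV'_\bbC$. By the functional calculus, $B'$ is a pseudodifferential operator whose symbol is supported near the origin, modulo $O(h^\infty)$ in the Schwartz class.

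The Koszul complex is exact, so for $m>0$ the sums of the spaces $S^{m-j}V'_\bbC\otimes\bigwedge^jV'_\bbC$ over even and over odd $j$ are isomorphic $H'$-modules. Hence only $m=0$ contributes to the trace of $B^\pi\otimes B'$ on $H'$-invariants, and this trace equals $\tr B^\pi$.

Now $B^\pi\otimes B'$ has the form \eqref{eq:model} for the slice $V\oplus V'$. It therefore comes from an element of $\Psi_c$ supported in a small tube in $G\times_{H'}(V\oplus V')$. This tube is an open subset of $G\times_KW$. Apply \eqref{eq:model} once more, with $(K,W,\fp)$ in place of $(H',V,\fs)$.
\end{proof}

\section{Counting equivariant polynomials}\label{sec:counting}

A subset of $\bbZ^r$ is called \emph{Presburger} if it is a finite Boolean combination of sets defined by affine inequalities and congruences with integer coefficients. Every Presburger set is a finite disjoint union of linear sets, and linear sets are Presburger \cite{gsp,ito}. After translation by $\delta$, the set $\Lambda$ is Presburger. We include a proof of the following known lemma because we need the partition to be independent of the polynomial.

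\begin{lemma}\label{lem:pres}
Let $S\subset\bbZ^r\times\bbN^s$ be Presburger, with fibers $S_m$ over $m\in\bbZ^r$.
\begin{enumerate}
\item If $s=1$, there is a finite partition of $\bbZ^r$ into linear sets, over each of which $S_m$ is a disjoint union of a fixed number of progressions $\{a(m),a(m)+q,\dots,b(m)\}$. Here $q$ is constant, $a$ is affine, and $b$ is affine or $+\infty$.
\item If all the $S_m$ are finite, there is a finite partition of $\bbZ^r$ into linear sets such that, for every polynomial $p$, the sum $\sum_{k\in S_m}p(m,k)$ is polynomial in $m$ on each part.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix the residue class of $k$ modulo a sufficiently divisible $q$, and that of $m$ modulo a sufficiently divisible multiple of $q$. Each congruence is then true or false. Each inequality involving $k$ becomes $k\geq a_i(m)$ or its negation, where $a_i$ is affine with values in the class of $k$. Subdividing according to the order of the $a_i(m)$ and the remaining inequalities gives (1). The sum of a polynomial over a finite progression is polynomial in its endpoints, so (2) follows by induction on $s$.
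\end{proof}

Identify the span of the Hermite functions on $W$ with $\bbC[W]$. The eigenspaces of the oscillator become the spaces $\bbC[W]_l$ of homogeneous polynomials. Let $\cW$ be the algebra of polynomial differential operators on $\bbC[W]\otimes F$, and put $E_l=\bbC[W]_l\otimes F$. Let $\Pi_l$ be the orthogonal projection onto $(E_l\otimes\cH_\pi)^K$. By Lemma \ref{lem:bounds},
\begin{equation}\label{eq:rank}
\operatorname{rank}\Pi_l\leq\dim E_l\leq C(1+l)^{\dim W},\qquad\operatorname{range}\Pi_l\subset E_l\otimes\cH_\pi(C+Cl).
\end{equation}

\begin{prop}\label{prop:poly}
For each series there is a finite partition of $\bbN\times\Lambda$ into linear sets with the following property. For every $u\in\cW\otimes U(\fg)$, the trace $\tr(\Pi_lu\Pi_l)$, computed in $\pi_{\lambda,\nu}$, is a polynomial in $(l,\lambda,\nu)$ on each part.
\end{prop}
\begin{proof}
Averaging over $K$ and over the circle acting by $e^{il\theta}$ on $E_l$, we may assume that $u$ is $K$-invariant and lies in $\cW_0\otimes U(\fg)$, where $\cW_0$ is the subalgebra preserving $l$. Note that $\fk$ acts on all the $E_l$ through fixed elements of $\cW_0$.

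We first remove the induction. Evaluation at the identity is an isomorphism
$$
(E_l\otimes\cH_\pi)^K\cong(E_l\otimes\sigma_\lambda\otimes\vartheta)^{K_0\Gamma}=(E'_l\otimes\sigma_\lambda)^{K_0},
$$
where $E_l'$ is the subspace of $E_l$ on which $\Gamma$ acts by $\vartheta^{-1}$. Write $U(\fg)=U(\fm+\fa+\mathfrak n_+)U(\fk)$. Let $f$ be a $K$-invariant vector, and let $u_1$ and $u_2$ belong to the two factors. The value of $\pi(u_1u_2)f$ at the identity is obtained from $f(1)$ by applying the antipode of $u_2$ in $E_l$, and $u_1$ in the inducing representation. So $u$ acts as an element $u'\in\cW_0\otimes U(\fm)$ which is polynomial in $\nu$ and independent of $l$ and $\lambda$. By averaging, we may take $u'$ to be $K_0\Gamma$-invariant.

Next we replace $\sigma_\lambda$ by $\cV_\lambda$. Let $\cV_\lambda\to I^\bullet$ be an injective resolution of $(\fm,T)$-modules. Restriction to $(\fk_0,T)$ and tensoring with $E_l'$ have exact left adjoints. Hence $E'_l\otimes I^\bullet$ is an injective resolution of the $(\fk_0,T)$-module $E_l'\otimes\cV_\lambda$, and $u'$ acts on it as a chain map extending its action on $E_l'\otimes\cV_\lambda$. Since $(E_l'\otimes\mathsf ZI^j)^{K_0}=(E_l'\otimes I^j)^{\fk_0}$, we get isomorphisms
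$$
(E_l'\otimes R^j\mathsf Z(\cV_\lambda))^{K_0}\cong H^j(\fk_0,T;E_l'\otimes\cV_\lambda)
$$
which commute with $u'$. The standard complex computing the right side is finite-dimensional. By \eqref{eq:zuck} and the Hopf trace formula,
$$
\tr(\Pi_lu\Pi_l)=\sum_j(-1)^{j+s_0}\tr\Big(u'\Big|\big(\textstyle\bigwedge^j(\fk_0/\ft)^*\otimes E_l'\otimes\cV_\lambda\big)^T\Big).
$$

Finally, choose coordinates $w$ on $W_\bbC$, and bases of $F$ and $\bigwedge(\fk_0/\ft)^*_\bbC$, which diagonalize the abelian group $T\Gamma$. Fix a vector from each of these two bases and multiply by the monomial $w^az^b$. The product belongs to the complex exactly when $|a|=l$, its $T$-weight is zero, and $a$ satisfies the congruences imposed by $\Gamma$. These are Presburger conditions on $(l,\lambda,a,b)$. They do not involve $u$, and have finitely many solutions for given $(l,\lambda)$. Since $u'$ is a differential operator in $(w,z)$ with coefficients polynomial in $(w,z,\lambda,\nu)$, its diagonal matrix entries are polynomials in $(a,b,\lambda,\nu)$. The proposition follows from Lemma \ref{lem:pres}(2).
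\end{proof}

\section{Asymptotic expansion of the equivariant trace}\label{sec:expansion}

We can now state the main theorem precisely.

\begin{thm}\label{mainthm}
For each series there are an integer $D$ and a finite partition of $\Lambda$ into linear sets, depending only on the action, with the following property. For $B\in\Psi_c(X)$ and each part $S$ there are $c_j\in C^\infty(\ft^*\times\fa^*)$ such that, for all $J$,
\begin{equation}\label{eq:main}
\tr B^{\pi_{\lambda,\nu}}=h^{-D}\sum_{j<J}h^jc_j(h\lambda,h\re\nu)+O(h^{J-D}).
\end{equation}
The $c_j$ depend on $\im\nu$ and stay bounded in $C^\infty$ for $|\im\nu|\leq C_0$. The remainder is uniform for $\lambda\in S$, $|\im\nu|\leq C_0$ and $(h\lambda,h\nu)$ in any bounded set.

If $B$ is the operator of Lemma \ref{lem:calculus}, then \eqref{eq:main} is the expansion of $\mu_{\pi_{\lambda,\nu},h}(\rho)$ for real $\nu$. In the notation of Lemma \ref{lem:char},
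$$
\mu_{\pi,h}(\rho)=\sum_im_i\tr B^{\pi_i}+O(h^\infty)
$$
uniformly over all irreducible unitary $\pi$, and $\mu_{\pi,h}(\rho)=0$ when $h|\pi|$ is large.
\end{thm}

The analytic tool is the following lemma. Let $\Omega=\bbN^s\times\bbR^{s'}$ and $\overline\Omega=[0,\infty)^s\times\bbR^{s'}$. We use the maximum norm and write $\jb z=1+|z|$.

\begin{lemma}[Interpolation lemma]\label{lem:interp}
Let $R\geq1$ and $m\in\bbN$. Let $q_j$ be polynomials such that, for $k\in\Omega$ and $0<h\leq1/(10R)$,
$$
|q_j(k)|\leq\jb k^m\frac{R^j(\jb k+j)^j}{j!},\qquad\Big|\sum_{j\geq0}h^jq_j(k)\Big|\leq\jb k^m .
$$
Then there are smooth functions $\psi_i$ on $\overline\Omega$ with $|\partial^\gamma\psi_i(z)|\leq C_{i,\gamma}(R\jb z)^{m+4i+4|\gamma|}$ such that, for the same $k$ and $h$ and all $I$,
\begin{equation}\label{eq:interp}
\Big|h^m\sum_jh^jq_j(k)-\sum_{i<I}h^i\psi_i(hk)\Big|\leq C_Ih^I(R\jb{hk})^{m+4I}.
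\end{equation}
The constants do not depend on $R$ or on the $q_j$.
\end{lemma}
\begin{proof}
The first hypothesis forces $\deg q_j\leq j+m$. We begin by extending it to complex points $z$. Put $J=j+m+1$ and $g=\lceil\jb z/J\rceil$, and interpolate $q_j$ on the grid $\{0,g,\dots,Jg\}^{s+s'}\subset\Omega$. We have $|z|\leq Jg\leq\jb z+J$. In each variable, the absolute values at $z$ of the Lagrange basis polynomials have sum at most
$$
\sum_{i=0}^J\frac{(2J)^J}{i!(J-i)!}\leq(4e)^J.
$$
Hence $|q_j(z)|\leq C^{j+1}R^j(\jb z+j)^{j+m}/j!$. The homogeneous polynomial $\tilde q_j(z,h)=h^{j+m}q_j(z/h)$ therefore satisfies
$$
|\tilde q_j(z,h)|\leq C^{j+1}R^j\big(|z|+(j+1)|h|\big)^{j+m}/j!
$$
for all complex $z$ and $h$.

Fix a small constant $\eps>0$. Let $r\geq1$ and $J_0=\lceil Rr/\eps\rceil$. For $|z|\leq2r$, $|h|\leq\eps/R$ and $j\geq J_0$ we have $|z|+(j+1)|h|\leq4\eps j/R$, so $|\tilde q_j|\leq C2^{-j}$. Thus $\psi=\sum_j\tilde q_j$ is holomorphic on $\bbC^{s+s'}\times\{|h|<\eps/R\}$. On the polydisc just considered, $\psi=P+P'$, where $P=\sum_{j<J_0}\tilde q_j$ has degree at most $J_1=J_0+m$, and $|P'|\leq C$.

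Let $\square=\{z\in\overline\Omega:|z|\leq r\}$ and $h_1=1/(4(s+1)J_1^2)$, and fix $0<h\leq h_1$. By the second hypothesis, $|P(\cdot,h)|\leq Cr^m$ on $\square\cap h\Omega$. Markov's inequality states that a polynomial $p$ of degree at most $J_1$ satisfies $\sup|p'|\leq2J_1^2\ell^{-1}\sup|p|$ on an interval of length $\ell$. Rounding the first $s$ coordinates down to multiples of $h$, we find
$$
\sup_\square|P(\cdot,h)|\leq Cr^m+2sJ_1^2h\sup_\square|P(\cdot,h)|.
$$
Since $2sJ_1^2h\leq\frac12$, it follows that $|P|\leq2Cr^m$ on $\square\times[0,h_1]$. Apply Markov's inequality to $P$ in all variables on this box, and Cauchy's inequality to $P'$. As $J_1\asymp Rr$, we obtain
$$
|\partial_{z,h}^\gamma\psi|\leq C_\gamma(Rr)^{m+4|\gamma|}\quad\text{on }\square\times[0,h_1].
$$

Put $\psi_i=\partial_h^i\psi(\cdot,0)/i!$. The bounds on $\psi_i$ follow by taking $r=\jb z$. With $r=\jb{hk}$, Taylor's formula gives \eqref{eq:interp} for $h\leq h_1$. For $h>h_1$ the number $h(Rr)^4$ is bounded below, and each term on the left of \eqref{eq:interp} is separately bounded by the right side.
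\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The assertions about $\mu_{\pi,h}$ follow from \eqref{eq:main}, \eqref{eq:trace} and Lemmas \ref{lem:char} and \ref{lem:calculus}. To prove \eqref{eq:main}, write $\pi=\pi_{\lambda,\nu}$ and replace $B^\pi$ by the operator $\mathbf B^\pi$ of Proposition \ref{prop:linear}. Dilate $W$ by $\sqrt h$, so that the semi-classical oscillator has eigenvalue $hl$ on $\bbC[W]_l$. The symbol $b$ has compact support. Hence, when $hl$ is large enough, the restriction of $\Op_h(b_Z)$ to $E_l$ has norm $O(h^J\jb{hl}^{-J}\jb Z^{-J})$ for all $J$. By \eqref{eq:rank},
\begin{equation}\label{eq:sum}
\tr\mathbf B^\pi=\sum_{l\geq0}\phi(hl)\tr(\Pi_l\mathbf B^\pi\Pi_l)+O(h^\infty),
\end{equation}
where $\phi\in C_0^\infty(\bbR)$ equals $1$ on a large interval.

For $Z=(Z_1,Z_2)$, with $Z_1=(\xi,x)\in W\oplus W$ and $Z_2\in\fp$, let $L=\xi\cdot w-ix\cdot\partial_w$ on $L^2(W)$. By Fourier inversion, $\tr(\Pi_l\mathbf B^\pi\Pi_l)$ is a sum, over a basis of elements $\Xi\in\End F$, of integrals
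\begin{equation}\label{eq:fourier}
\int\chi(hZ_2)\,\hat b(Z;h)\,\Psi_Z\,dZ,\qquad\Psi_Z=\tr\Big(\Pi_l\big(e^{i\sqrt hL}\otimes\Xi\otimes\pi(e^{hZ_2})\big)\Pi_l\Big).
\end{equation}
Here $\hat b$ is a Schwartz function of $Z$ depending smoothly on $h$.

Fix $\im\nu$, and let $(l,\lambda)$ range over one of the linear sets of Proposition \ref{prop:poly}. Its coordinates in $\bbN^s$, together with $\re\nu$, form a point $k\in\Omega$, and $l+|\pi|\leq C\jb k$. Odd powers of $L$ change the parity of $l$ and so do not contribute to $\Psi_Z$. Expanding the exponentials gives $\Psi_Z=\sum_jh^jq_j(k)$, where
$$
q_j(k)=\sum_{a+a'=j}\frac{(-1)^a}{(2a)!\,a'!}\tr\Big(\Pi_l\big(L^{2a}\otimes\Xi\otimes\pi(Z_2)^{a'}\big)\Pi_l\Big).
$$
By Proposition \ref{prop:poly}, every $q_j$ is a polynomial. Since $L$ is a combination of creation and annihilation operators, $L^{2a}$ has norm at most $(C|Z_1|^2(1+l+a))^a$ on $\bbC[W]_l$. By \eqref{eq:growth} and \eqref{eq:rank}, $\pi(Z_2)^{a'}$ has norm at most $(C|Z_2|(\jb k+a'))^{a'}$ on the range of $\Pi_l$. Up to a constant factor, the first hypothesis of Lemma \ref{lem:interp} therefore holds with $m=\dim W$ and $R=C\jb Z^2$. The same estimates justify the expansion of the exponentials for $h\leq1/(10R)$.

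For the second hypothesis, note that $e^{i\sqrt hL}$ is unitary and that $\pi(e^{hZ_2})$ is uniformly bounded for $|hZ_2|\leq1$. So $|\Psi_Z|\leq C\jb k^m$ whenever $|hZ_2|\leq1$. The lemma gives
$$
h^m\Psi_Z=\sum_{i<I}h^i\psi_i(Z,hk)+O\big(h^I(\jb Z^2\jb{hk})^{m+4I}\big).
$$
This remains true for $1/(10R)<h\leq1$ on the support of $\chi(hZ_2)$, by the last sentence of the proof of the lemma. The remainder and all derivatives of the $\psi_i$ in $hk$ grow polynomially in $Z$. We may thus integrate against $\hat b$ in \eqref{eq:fourier}, and then drop $\chi$ and expand $\hat b$ in $h$. The resulting coefficients are smooth functions of $hk\in\overline\Omega$. Extend them smoothly across the boundary by a continuous linear extension operator. Since $hk$ is a linear function of $(hl,h\lambda,h\re\nu,h)$, Taylor's formula yields
$$
\phi(hl)\tr(\Pi_l\mathbf B^\pi\Pi_l)\sim h^{-m}\sum_ih^ig_i(hl,h\lambda,h\re\nu)
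$$
on our linear set. The $g_i$ are smooth and have compact support in the first variable.

It remains to sum over $l$ in \eqref{eq:sum}, which has $O(1/h)$ terms. By Lemma \ref{lem:pres}(1), after a partition of $\Lambda$ into linear sets, $l$ runs over progressions with endpoints affine in $\lambda$. A finite progression is a difference of two infinite ones. For these the Euler--Maclaurin formula reads
$$
\sum_{i\geq0}g(t+qhi)\sim\frac1{qh}\int_t^\infty g-\sum_{j\geq1}\frac{\mathsf B_j}{j!}(qh)^{j-1}g^{(j-1)}(t),
$$
where the $\mathsf B_j$ are the Bernoulli numbers, and it is uniform in $t$ and in parameters. Here $t$ is $h$ times an affine function of $\lambda$, hence a linear function of $(h\lambda,h)$. A last Taylor expansion gives \eqref{eq:main} with $D=m+1$. None of the partitions depended on $B$.
\end{proof}

\section{Weyl laws}\label{sec:weyl}

The exponent $D$ above is not optimal, since the first coefficients may vanish. In this section we find the true order along a ladder and then count eigenvalues.

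\begin{defn}\label{def:ladder}
A \emph{ladder} is a sequence of unitary representations $\pi_N\in\cR$, indexed by an arithmetic progression, whose characters have the form
$$
\Theta_{\pi_N}=\sum_{i=1}^Im_i\,\Theta_{\pi_{(\lambda_i,\nu_i)+N\alpha_i}}.
$$
Here the $m_i$ are fixed integers, the $\alpha_i$ are real, and the $i$th term lies in a fixed series and has the infinitesimal character of $\pi_N$. The \emph{level} is $\alpha=\alpha_1\in(\ft+\fa)^*\subset\fg^*$.
\end{defn}

Constant sequences are ladders of level $0$ by Lemma \ref{lem:char}. Fix a ladder, put $h=1/N$, and take $H\subset K$. The linear set containing the discrete parameter of the $i$th term is an eventually periodic function of $N$. We restrict $N$ to a residue class on which these sets are eventually constant, both for $X$ and for $G/H$. By Theorem \ref{mainthm} and Taylor's formula,
\begin{equation}\label{eq:ray}
\tr B^{\pi_N}\sim\sum_{j\geq0}c_j(B)h^{j-D}\qquad\text{for all $B$ in $\Psi_c(X)$ or $\Psi_c(G/H)$.}
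\end{equation}

\subsection{The leading term}\label{sec:leading}
Let $e\geq0$ be the least integer such that $\tr B^{\pi_N}=O(h^{-e})$ for all $B\in\Psi_c(G/H)$. Then
$$
\omega(a)=\lim_{N\to\infty}(2\pi h)^e\tr B^{\pi_N}
$$
exists, and depends only on the leading symbol $a\in C_0^\infty(\mathfrak h^\perp)^H$ of $B$. By \eqref{eq:ray}, $\omega\neq0$ if $e>0$. Put $m_N(t)=\dim\cH_{\pi_N}(tN)^H$.

\begin{lemma}\label{lem:omega}
The functional $\omega$ is a positive measure, and $m_N(t)=O(N^e)$ for each $t$. If $\omega=0$, then $m_N(t)=0$ for large $N$.
\end{lemma}
\begin{proof}
Considering $B^*B$ shows that $\omega(|a|^2)\geq0$. If $a\geq0$ and $a_1$ is real and equal to $1$ on the support of $a$, then $a+\eps a_1^2$ is the square of a smooth function. So $\omega(a)\geq0$.

On $G/H$, formula \eqref{eq:model} reads $B^\pi=\int\chi(hZ)a_Z\,\pi(e^{hZ})\,dZ$, acting on $\cH_\pi^H$. By \eqref{eq:growth} and unitarity, $\|\pi_N(e^{hZ})v-v\|\leq C_t|Z|\|v\|$ for $v\in\cH_{\pi_N}(tN)$. By dilating a symbol with $a(0)=1$, we can make $\int|Z||a_Z|\,dZ$ so small that $\|B^{\pi_N}v-v\|\leq\frac12\|v\|$ on this space. Then $m_N(t)\leq4\tr(B^*B)^{\pi_N}$, which gives the remaining claims.
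\end{proof}

Let $\cE_N$ be the spectral subspace of $\op_h^{\pi_N}$ for a fixed compact interval, with orthonormal basis $(f_j)$. Restriction identifies $L^2(X)^{\pi_N}$ with $L^2(Y,\cH_{\pi_N})^K$, for a suitable smooth density $dy$. Let $\theta_N$ be the image of $\sum_j|f_j|^2dy$ on $Y/K=X/G$.

\begin{lemma}\label{lem:singular}
For large fixed $t$ we have $\dim\cE_N\leq CN^\kappa m_N(t)$. If $U_\eps$ is the $\eps$-neighborhood of $(X\setminus X_0)/G$, then
$$
\lim_{\eps\to0}\limsup_{N\to\infty}N^{-\kappa-e}\theta_N(U_\eps)=0.
$$
\end{lemma}
\begin{proof}
Let $\Pi^t$ be the projection onto $\cH_{\pi_N}(tN)$, and define $\theta_N^t\leq\theta_N$ by using $\Pi^tf_j$ in place of $f_j$. Lemma \ref{lem:calculus}(2), applied to derivatives along $K$-orbits, shows that $\theta_N-\theta_N^t$ has mass at most $Ct^{-2}\dim\cE_N$.

Fix $y\in Y$, with isotropy group $H'$ and slice $V$. Let $v_0\in V$ be a principal point and let $\Sigma\subset V$ be the linear subspace normal to its orbit. Then $\dim\Sigma=\kappa$, the set $H'\Sigma$ has nonempty interior, and $\Sigma$ is fixed pointwise by a $K$-conjugate of $H$. An equivariant polynomial map $V\to\cH_{\pi_N}(tN)$ is determined by its restriction to $\Sigma$. Such maps of degree at most $l$ therefore form a space of dimension at most $(1+l)^\kappa m_N(t)$.

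For small $\eps\geq h$, consider $\mathcal A=1-h^2\sum\partial_{v_i}^2+|v|^2/\eps^2$ on $L^2(V,\cH_{\pi_N}(tN))^{H'}$. Its eigenfunctions with eigenvalue at most $r\geq1$ are a fixed Gaussian times equivariant polynomials of degree at most $\eps rN$. There are at most $(2\eps rN)^\kappa m_N(t)$ of them. Hence $\tr\mathcal A^{-2k}\leq C(\eps N)^\kappa m_N(t)$ for $2k>\kappa$. Let $\psi$ be a radial cutoff on $V$. By Lemma \ref{lem:calculus}(2) and equivariance, the map $f\mapsto\mathcal A^k\psi(v/\eps)\Pi^tf|_V$ is uniformly bounded on $\cE_N$. Composing with $\mathcal A^{-k}$ and taking the Hilbert--Schmidt norm, we get
\begin{equation}\label{eq:ball}
\theta_N^t(\operatorname{ball}(y,\eps))\leq C_y(\eps N)^\kappa m_N(t),\qquad h\leq\eps\leq\eps_y .
\end{equation}
A finite cover gives $\dim\cE_N\leq CN^\kappa m_N(t)+Ct^{-2}\dim\cE_N$, and the first claim follows.

Suppose the second claim fails. Then for large $t$, some weak limit $\theta$ of the bounded measures $N^{-\kappa-e}\theta_N^t$ gives positive mass to $(X\setminus X_0)/G$. By \eqref{eq:ball} and Lemma \ref{lem:omega}, $\theta$ has finite upper $\kappa$-density at every point. So it vanishes on sets of $\kappa$-dimensional Hausdorff measure zero. But $(X\setminus X_0)/G$ is a finite union of strata of dimension less than $\kappa$, a contradiction.
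\end{proof}

\begin{proof}[Proof of \eqref{eq:ladder}]
If $\omega=0$, the two lemmas give $\cE_N=0$ for large $N$. Otherwise put $d=\kappa+e$. In a tube around a principal orbit, $H$ acts trivially on $V=\bbR^\kappa$. The trace of \eqref{eq:model} is then $(2\pi h)^{-\kappa}$ times the trace of the operator on $G/H$ with symbol $\int b\,dv\,d\eta$. So, for $B$ supported in this tube,
$$
(2\pi h)^d\tr B^{\pi_N}\to\int b(v,\eta,\zeta;0)\,dv\,d\eta\,d\omega(\zeta).
$$
The left side is intrinsic, so the measures $dv\,d\eta\,d\omega$ fit together to a measure $\vol$ on $T^*X_0/G$. For invariant $\psi$ with compact support in $X_0/G$, we obtain
$$
(2\pi h)^d\tr(\psi\rho(\op_h^{\pi_N}))\to\int\psi\,\rho(p_0)\,d\vol .
$$
Lemma \ref{lem:singular} allows us to let $\psi$ increase to $1$. Comparing with \eqref{eq:ray} gives \eqref{eq:ladder}. By the Banach--Steinhaus theorem, the $\mu_j$ are distributions, and for $\rho$ supported in a fixed interval each remainder is bounded in terms of a $C^k$ norm of $\rho$.
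\end{proof}

Since $\mu_0\neq0$, the two lemmas also give
\begin{equation}\label{eq:order}
m_N(t)\asymp N^{d-\kappa}\quad\text{for large fixed $t$.}
\end{equation}

Suppose now that $H$ is trivial and that $\pi_N=\pi_{(\lambda,\nu)+N\alpha}$, with $\nu$ real and $\alpha$ a regular element of $\fg^*$. For a torus this is no restriction on $\alpha$. Rossmann's formula \cite{ro} states that $\Theta_{\pi_N}\circ\exp$, times the square root of the Jacobian of $\exp$, agrees on a fixed neighborhood of $0$ with the Fourier transform of the coadjoint orbit of $(\lambda,\nu)+N\alpha$. Here an orbit of dimension $2e'$ carries $(2\pi)^{-e'}$ times its Liouville measure. Orbital integrals of Schwartz functions are continuous at regular semisimple elements. Hence $\omega$ is the Liouville measure of the orbit $\mathcal O_\alpha$, and $e=\frac12\dim\mathcal O_\alpha$. In this case $\vol$ is the symplectic volume of the part of the reduced space $\Phi^{-1}(\mathcal O_\alpha)/G$ lying over $X_0$, and $2d$ is its dimension.

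\subsection{The sharp remainder}
From now on we omit $\pi_N$ from the notation for operators. Put $U(t)=e^{-it\op_h/h}$.

\begin{lemma}\label{lem:wave}
If $E$ is non-critical and $\rho$ is supported near $E$, there is a $t_0>0$ such that, for all $k$,
$$
|\tr(U(t)\rho(\op_h))|\leq C_kh^{-d}\jb{t/h}^{-k},\qquad|t|\leq t_0.
$$
\end{lemma}
\begin{proof}
Any $B\in\Psi_c(X)$ equals $B\rho_1(\op_h)+O(h^\infty)$ for a suitable $\rho_1\geq0$. So its trace norm is $O(h^{-d})$, uniformly in bounded families. This settles the case $|t|\leq h$.

The Hamiltonian vector of $p_0$ at a point is fixed by the isotropy group of that point. If it is not tangent to the orbit, the slice theorem therefore gives an invariant function $q$, compactly supported modulo $G$, with $\{p_0,q\}\neq0$ at the point. By Lemma \ref{lem:calculus} and an invariant partition of unity, it suffices to estimate $\tr(U(t)B)$ in two cases.

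Suppose first that $f\circ\Phi\neq f(\alpha)$ on the microsupport of $B$, for a homogeneous invariant polynomial $f$. The symmetrization of $f$ defines an invariant semi-classical differential operator with leading symbol $f\circ\Phi$. It acts on $C^\infty(X)^{\pi_N}$ by a scalar, which is a polynomial in $h$ with constant term $f(\alpha)$. The difference of this operator and this scalar acts by zero, and is elliptic on the microsupport of $B$. So $B$ acts with trace norm $O(h^\infty)$.

Suppose next that $\{p_0,q\}\neq0$ on the microsupport of $B$, and let $Q\in\Psi_c(X)$ have symbol $q$. Solving the transport equations of Egorov's theorem gives $Q(t)\in\Psi_c(X)$, with $Q(0)=Q$ and $\dot Q(t)-\frac ih[\op_h,Q(t)]$ negligible. By Lemma \ref{lem:trace}, $U(t)Q(t)=QU(t)+O(h^\infty)$ in trace norm. For $|t|\leq t_0$, the operator $(Q(t)-Q)/t$ is uniformly elliptic on the microsupport of $B$. Thus $tB=(Q(t)-Q)B'$ modulo negligible operators, where $B'=B'(t)$ is bounded in $\Psi_c(X)$ and has no larger microsupport. Therefore
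$$
t\tr(U(t)B)=\tr(U(t)[B',Q])+O(h^\infty)=h\tr(U(t)B_1)+O(h^\infty),
$$
where $B_1=h^{-1}[B',Q]$ is again bounded in $\Psi_c(X)$, with no larger microsupport. Repeating this $k$ times proves the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{eq:sharp}]
Let $\rho\geq0$ be supported near $a$ or near $b$, and let $g_h$ be the Fourier transform of the positive measure $\mathsf m_h=(2\pi h)^d\rho\,\mu_{\pi_N,h}$. Lemma \ref{lem:wave} says that $g_h(\tau)=O(\jb\tau^{-k})$ for $|\tau|\leq t_0/h$ and all $k$. Applying \eqref{eq:ladder} to $\rho(E)e^{-i\tau E}$ gives
$$
g_h(\tau)=\widehat{\rho\mu_0}(\tau)+h\,\widehat{\rho\mu_1}(\tau)+O(h^2\jb\tau^{k_0})
$$
for some $k_0$. Letting $h\to0$ shows that $\widehat{\rho\mu_0}$ decreases rapidly, so $\rho\mu_0$ has a smooth density. Taking $h$ comparable to a large negative power of $\jb\tau$ shows that $\widehat{\rho\mu_1}$ decreases rapidly too. The remainder is thus also $O(\jb\tau^{-k_0-4})$ for $|\tau|\leq t_0/h$. Taking the geometric mean of its two bounds, we get
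$$
|g_h(\tau)-\widehat{\rho\mu_0}(\tau)|\leq Ch\jb\tau^{-2},\qquad|\tau|\leq t_0/h.
$$

Choose a Schwartz function $\phi\geq0$ of integral $1$, with $\phi(0)>0$ and $\hat\phi$ supported in $(-t_0,t_0)$. Put $\phi_h=h^{-1}\phi(\cdot/h)$. Then $(\mathsf m_h-\rho\mu_0)*\phi_h=O(h)$ uniformly. In particular $\mathsf m_h*\phi_h$ is bounded, so $\mathsf m_h$ gives mass $O(h)$ to every interval of length $h$. The same is true of $\rho\mu_0$. Consequently, convolution with $\phi_h$ changes the mass of $[a,b]$ by $O(h)$ for both measures, and $\mathsf m_h([a,b])=(\rho\mu_0)([a,b])+O(h)$.

The indicator function of $[a,b]$ is the sum of two functions of the form $\rho1_{[a,b]}$ and a function in $C_0^\infty(\bbR)$. Applying \eqref{eq:ladder} to the last one completes the proof of Theorem \ref{thm:ladder}.
\end{proof}

\subsection{The Laplacian in a fixed representation}
\begin{proof}[Proof of Theorem \ref{thm:fixed}]
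Take $\op_h=h^2\Delta$ and the constant ladder $\pi$. No residue classes are needed, and Theorem \ref{mainthm} gives \eqref{eq:ladder} for all real $h\to0$. Since $\cH_\pi^H\neq0$, Lemma \ref{lem:omega} shows that $\omega\neq0$. Rescaling $h$ shows that the nonzero measure $\mu_0$ satisfies $\mu_0([0,E])=E^{d/2}\mu_0([0,1])$. So $\mu_0([0,1])>0$.

We claim that $1$ is non-critical. Suppose that at a unit covector, with moment $\zeta\in\mathcal N_0$, the Hamiltonian vector field equals the vector field generated by $Z\in\fg$. Pairing with the tautological form gives $\zeta(Z)=2$. As $\Phi$ is conserved, $\zeta([Z,\fg])=0$. But $\zeta$ is nilpotent, so by the Jacobson--Morozov theorem there is a $Z'\in\fg$ with $\zeta=\zeta([\,\cdot\,,Z'])$. This gives $\zeta(Z)=0$, a contradiction. Now apply \eqref{eq:sharp} to $[-1,1]$. This proves the Weyl law for $E=N^2$, and for all $E$ by monotonicity.

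For the heat trace, use a dyadic partition of unity to write $e^{-E}=\sum_{k\geq0}\rho_k(4^{-k}E)$ for $E\geq0$. The $\rho_k$ are supported in a fixed interval, and their $C^j$ norms decrease faster than any power of $2^{-k}$. Then $\tr e^{-h^2\Delta^\pi}=\sum_k\mu_{\pi,2^{-k}h}(\rho_k)$, and the expansions \eqref{eq:ladder} can be summed term by term.

Finally, $\dim\cH_\pi(r)\asymp r^{\operatorname{Dim}\pi}$, where $\operatorname{Dim}\pi$ is the Gelfand--Kirillov dimension \cite{vo}. Together with \eqref{eq:order}, this gives the last assertion.
\end{proof}

\section{Solvable groups}\label{sec:solv}

We finish by showing that reductivity cannot simply be omitted, even for free actions. Let a unimodular Lie group $G$ act on $X=G$ by left translations. For the left-invariant metric with orthonormal basis $Z_i$, the operator $\Delta^\pi$ is $-\sum\pi(Z_i)^2$ on $\cH_\pi$.

\begin{prop}\label{prop:solv}
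\begin{enumerate}
\item There is a unimodular solvable group of dimension $3$, with irreducible unitary representations $\pi_N$ attached to closed coadjoint orbits through $\zeta+N\alpha$, such that for $\op_h=h^2\Delta$,
$$
\lim_{N\to\infty}\frac{\mu_{\pi_N,1/N}(\rho)}{N\log N}=\frac1{2\pi}\int_\bbR\rho(\xi^2)\,d\xi .
$$
\item There is a nilpotent group of dimension $6$, with an irreducible unitary representation $\pi$, such that the number of eigenvalues of $\Delta^\pi$ in $[0,E]$ is comparable to $E^{3/2}\log E$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), take $[Z_0,Z_1]=Z_1$, $[Z_0,Z_2]=-Z_2$ and $[Z_1,Z_2]=0$. In the representation attached to $Z_2^*+NZ_1^*$, the basis acts on $L^2(\bbR)$ by $\partial_x$, $iNe^x$ and $ie^{-x}$. So
$$
h^2\Delta^{\pi_N}=-h^2\partial_x^2+e^{2x}+N^{-2}e^{-2x}.
$$
Fix $E>0$ and a large $r$. The potential is at most $2e^{-2r}$ on $[r-\log N,-r]$, and exceeds $E$ outside $[-r-\log N,r]$. By Dirichlet--Neumann bracketing, letting first $N$ and then $r$ tend to infinity, the number of eigenvalues up to $E$ is asymptotic to $\pi^{-1}\sqrt E\,N\log N$. This is equivalent to the claim.

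Part (2) is a variant of Simon's example \cite{si}. Take the Lie algebra with basis $\partial_x,\partial_y,ixy,ix,iy,i$, acting on $L^2(\bbR^2)$. It contains the Heisenberg algebra, so the representation is irreducible, and
$$
\Delta^\pi=-\partial_x^2-\partial_y^2+(1+x^2)(1+y^2).
$$
On each unit square the potential varies by a bounded factor. The number of squares on which it is at most a given multiple of $E$ is comparable to $\sqrt E\log E$. Each square contributes $O(E)$ Neumann eigenvalues up to $E$, and none if the potential exceeds $E$ on it. If the potential is at most $E/2$ on a square, the number of Dirichlet eigenvalues up to $E$ is comparable to $E$. Bracketing gives the result.
\end{proof}

\end{document}
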